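\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\vare}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rem}[1]{\medskip\noindent{\em Remark #1 }}
\newcommand{\pf}[1]{\bigskip\noindent{\bf Proof of #1 }}
\newcommand{\step}[1]{\medskip\noindent{\em \underline{#1}} }

\begin{document}
\title{Euler's equations and the self-similar\\ particle trajectories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We follow the particle trajectories in similarity variables to prove Liouville theorems for blow-up profiles of the 3D incompressible Euler equations. The profiles are assumed to be $C^1$ and of sublinear growth, and the length scale of the blow-up is $(T-t)^\ga$. We show that every self-similar profile with $\ga<1/2$ is constant. No decay, symmetry or outgoing condition is needed. A discretely self-similar profile is constant in space if $\ga<0$, or if $\ga>0$ and its vorticity is $o(|y|^{-1/\ga})$, where $o$ cannot in general be replaced by $O$. This is the sharp form of a theorem of Chae. We also obtain restrictions on discretely self-similar profiles with $\ga<1/2$ that involve no decay, a restriction at the endpoint $\ga=1/2$, and a Liouville theorem for the magnetohydrodynamic system (MHD).

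\medskip
\noindent{\bf AMS Subject Classification Number:} 35Q31, 76B03, 76W05

\noindent{\bf keywords:} Euler equations, self-similar solution, discretely self-similar solution, particle trajectory, MHD
\end{abstract}

\section{The main theorems}

The motion of an ideal incompressible fluid in $\R^3$, with velocity $v$ and pressure $p$, is governed by the Euler equations
$$
(E)\quad \frac{\partial v}{\partial t}+(v\cdot\nabla)v=-\nabla p,\qquad \dv v=0 .
$$
We refer to \cite{maj} for the local theory and the classical blow-up criteria. Our subject is blow-up of self-similar or discretely self-similar type. Self-similar blow-up does occur for $C^{1,\beta}$ velocities \cite{elg,swzz}. One would like to know which exponents are possible, and how a profile must behave at infinity. Profiles with rapidly decaying vorticity were excluded in \cite{cha1,cha-shv,cha-tsai,cha}, restrictions coming from the energy were found in \cite{cha-shv,bro-shv,xue,cha-wolf}, and restrictions coming from the circulation in \cite{civ,civ2}.

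We place the singularity at $(x,t)=(0,0)$. For $\al\ne-1$ we put $\ga=\frac1{\al+1}$ and write, for $t<0$,
\begin{equation}\label{tr}
v(x,t)=|t|^{\ga-1}V(y,s),\quad p(x,t)=|t|^{2\ga-2}P(y,s),\quad y=\frac{x}{|t|^\ga},\quad s=-\log|t| .
\end{equation}
Then (E) becomes
$$
(SSE)_\al\quad \frac{\partial V}{\partial s}+(1-\ga)V+\ga(y\cdot\nabla)V+(V\cdot\nabla)V=-\nabla P,\qquad \dv V=0 .
$$
Stationary solutions of $(SSE)_\al$ give the self-similar solutions of (E). Solutions with period $S_0>0$ in $s$ give the discretely self-similar ones, for which $\lambda^\al v(\lambda x,\lambda^{\al+1}t)=v(x,t)$ with $\lambda=e^{\ga S_0}$.

By a solution we mean a classical one, with $V\in C^1(\R^{3+1})$ and with $P$, $\nabla P$ continuous. Nothing is assumed about $P$ at infinity. We write $\Om=\curl V$, and call $V$ {\em trivial} if it is independent of $y$. All conditions as $|y|\to\infty$ are understood to hold uniformly in $s$.

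Chae \cite[Theorem 1.1]{cha} considered time periodic solutions which are $C^2$ in $y$ and satisfy
\begin{equation}\label{grad}
|\nabla V(y,s)|=o(1)\quad\mbox{as } |y|\to\infty .
\end{equation}
He proved that they are trivial if $\al<-1$, or if $\al>-1$ and $|\Om|=O(|y|^{-k})$ for some $k>\al+1$. We replace (\ref{grad}) by the weaker condition
\begin{equation}\label{sub}
|V(y,s)|=o(|y|)\quad\mbox{as } |y|\to\infty ,
\end{equation}
and we reach the critical rate $k=\al+1$. For stationary solutions with $\al>1$, that is $0<\ga<1/2$, we remove the decay condition altogether.

\begin{thm}\label{t1}
Let $V$ be a time periodic solution of $(SSE)_\al$ satisfying (\ref{sub}). Then $V$ is trivial in each of the following cases.
\begin{itemize}
\item[(i)] $\al<-1$.
\item[(ii)] $\al>-1$, and $|\Om(y,s)|=o(|y|^{-\al-1})$ as $|y|\to\infty$.
\item[(iii)] $\al>1$, and $V$ is stationary.
\end{itemize}
\end{thm}

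\rem{1.1} By (i) and (iii), a nontrivial self-similar profile of sublinear growth has $\ga\ge1/2$. Energy methods lead to the threshold $\ga=2/5$. In particular, Chae and Wolf \cite{cha-wolf} excluded discretely self-similar profiles of sublinear growth for $\al\ge3/2$. Constantin, Ignatova and Vicol \cite{civ} obtained $\ga\ge1/2$ for smooth profiles with a local outgoing property, and for axisymmetric $C^2$ profiles. The hypotheses in the axisymmetric case were weakened in \cite[Proposition 6.1]{civ2}. Part (iii) requires neither the outgoing property nor symmetry. As explained in \cite{civ}, $\ga<1/2$ is the range in which viscosity is formally negligible, so that an Euler profile could serve as the leading term of a Navier--Stokes singularity. The question whether Kelvin's theorem forces a profile with $\ga\neq1/2$ to be irrotational was also raised in \cite{glp}.

\rem{1.2} For every sufficiently large $\ga$, Shao, Wei, Zhang and Zhang \cite[Theorem 1.1]{swzz} constructed nontrivial stationary solutions in $C^{1,\beta}_{loc}$ with $|V|=O(|y|^{1-1/\ga})$ and $|\Om|=O(|y|^{-\al-1})$. Hence (ii) is false with $O$ in place of $o$. The same holds for (\ref{sub}), in all three cases, since $V=(y_1,-y_2,0)$ is a solution for every $\al$.

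\medskip
Part (ii) comes from a lower bound for the vorticity which is valid at every time and at every large scale.

\begin{thm}\label{t2}
Let $\al>-1$, and let $V$ be a nontrivial time periodic solution of $(SSE)_\al$ satisfying (\ref{sub}). Assume either (\ref{grad}), or that $\sup_s\|\Om(\cdot,s)\|_{L^q}<\infty$ for some $q\in(3,\infty)$. Then there are $c,R_1>0$ and $\Lambda>1$ such that
\begin{equation}\label{low}
\big|\{y:\ R\le|y|\le\Lambda R,\ \ |\Om(y,s)|\ge cR^{-\al-1}\}\big|\ge cR^3\qquad\forall R\ge R_1,\ \forall s\in\R .
\end{equation}
In particular, $\Om(\cdot,s)\notin L^r(\R^3)$ for every $s$ and every $0<r\le\frac3{\al+1}$.
\end{thm}

\rem{1.3} The vorticity criteria of \cite[Theorem 4.1]{cha-shv} and \cite[Theorem 2.2]{cha-tsai} require $r<\frac3{\al+1}$. Lower bounds for the local energy of a profile were proved in \cite{bro-shv,xue}, and the rate $|y|^{-\al-1}$ for the vorticity was anticipated in \cite{xue}.

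\medskip
Part (iii) comes from a local statement. We define the transport velocity $W$ and the particle trajectories $Y_s(a)$ by
$$
W=\ga y+V,\qquad \frac{d}{ds}Y_s(a)=W(Y_s(a),s),\quad Y_0(a)=a .
$$

\begin{thm}\label{t3}
Let $\al>1$, let $(V,P)\in C^1(D)$ be a stationary solution of $(SSE)_\al$ in an open set $D\subset\R^3$, and let $K\subset D$ be compact. Then $\Om=0$ almost everywhere on the set
$$\{a:\ Y_s(a)\in K\ \mbox{ for all } s\le0\}.$$
In particular, $\Om$ vanishes in every $C^1$ domain $G\Subset D$ on whose boundary $W$ points strictly outward.
\end{thm}

\rem{1.4} The range $\al>1$ cannot be enlarged to any $\al\in(-1,1]$. The field $V=(-\frac12y_1-y_2,\ y_1-\frac12y_2,\ y_3)$ solves $(SSE)_\al$ for every $\al$, and has $\Om=(0,0,2)$. If $-1<\al\le1$, then $W\cdot y\ge0$, so all backward trajectories are bounded. If $\al>1$, exactly those on the $y_3$-axis are bounded, which shows that the exceptional null set is needed.

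\medskip
We have not been able to remove the stationarity from Theorem \ref{t1}(iii), nor to include $\al=1$. The next two theorems give what we can prove in these cases. The first says that for $\al>1$ a discretely self-similar profile cannot have a short period, and that a smooth one must have chaotic trajectories.

\begin{thm}\label{t4}
Let $\al>1$, and let $V$ be a nontrivial solution of $(SSE)_\al$ with period $S_0$, satisfying (\ref{sub}).
\begin{itemize}
\item[(i)] Suppose that $|V(y,s)|\le M(1+|y|)^{1-\beta}$ and $\|\nabla V(\cdot,s)\|_{C^\beta(\R^3)}\le M$ for all $y,s$, where $0<\beta<1$. Then $S_0\ge S_*$, where $S_*>0$ depends only on $\al,\beta,M$.
\item[(ii)] Suppose that $V\in C^\infty(\R^{3+1})$, and let $K_0$ be the compact set of points $a$ with $\sup_{s\in\R}|Y_s(a)|<\infty$. Then the topological entropy of the period map satisfies
$$h_{top}(Y_{S_0}|_{K_0})\ge\frac{\al-1}{\al+1}\,S_0 .$$
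\end{itemize}
\end{thm}

Part (i) is an inviscid counterpart of the theorem of \cite{cha-wolf2} on the Navier--Stokes equations with scaling factor close to $1$.

\begin{thm}\label{t5}
Let $\al=1$, and let $V\in C^3(\R^3)$ be a nontrivial stationary solution of $(SSE)_\al$ satisfying (\ref{sub}). Then $W$ has uncountably many nonconstant periodic orbits. If $V$ is axisymmetric, then the meridional field $(W^r,W^z)$ has uncountably many zeros in the half plane $r>0$.
\end{thm}

\rem{1.5} Thus a nontrivial axisymmetric $C^3$ profile of sublinear growth with isolated meridional stagnation points has $\ga>1/2$. Numerical evidence for an axisymmetric profile with $\ga=1/2$ is reported in \cite{gda}. Theorem \ref{t5} gives a necessary condition for an exact profile of that kind.

\section{Proof of the Main Theorems}

We write $B_R=\{|y|<R\}$ and $(\nabla V)_{ij}=\partial_jV_i$, and we use the operator norm for matrices. Under (\ref{sub}) the trajectories exist for all $s$, and each $Y_s$ is a $C^1$ diffeomorphism of $\R^3$.

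Two consequences of (\ref{sub}) will be used repeatedly. First, if $\Om\equiv0$, then $V(\cdot,s)$ is harmonic and sublinear, so $V$ is trivial. Second, if $\ga>0$, there is $R_0\ge1$ such that $|V|\le\frac\ga2|y|$ for $|y|\ge R_0$, and hence
\begin{equation}\label{out}
\frac\ga2\le\frac d{ds}\log|Y_s(a)|\le\frac{3\ga}2\qquad\mbox{whenever } |Y_s(a)|\ge R_0 .
\end{equation}
In that case $\overline B_R$ is invariant backward in time for every $R\ge R_0$, and every trajectory lies in $B_{R_0}$ for all sufficiently negative $s$.

Theorems \ref{t1}--\ref{t3} follow from five lemmas. The first contains the Kelvin and Cauchy formulas in similarity variables (cf.\ \cite{civ}). We include a proof because $V$ is only $C^1$.

\begin{lem}\label{l1}
Let $V$ solve $(SSE)_\al$ in an open set. As long as the trajectories involved stay in that set, we have $\det\nabla Y_s=e^{3\ga s}$ and, for every closed $C^1$ curve $\mathcal C$,
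\begin{gather}
\oint_{Y_s(\mathcal C)}V(\cdot,s)\cdot dy=e^{(2\ga-1)s}\oint_{\mathcal C}V(\cdot,0)\cdot dy,\label{kel}\\
\Om(Y_s(a),s)=e^{-(1+\ga)s}\,\nabla Y_s(a)\,\Om(a,0).\label{cau}
\end{gather}
Consequently $Z=\Om$ satisfies, with $\kappa=1$,
\begin{equation}\label{ode}
\frac d{ds}Z(Y_s(a),s)=\big(\nabla V(Y_s(a),s)-\kappa I\big)Z(Y_s(a),s).
\end{equation}
\end{lem}

The second lemma is the main step toward Theorem \ref{t3}. It makes no assumption on the zero set of $W$.

\begin{lem}\label{l2}
In the setting of Theorem \ref{t3}, suppose that $Y_s(a)\in K$ for all $s\le0$ and that $\Om(a)\ne0$. Then, as $s\to-\infty$, $Y_s(a)$ converges to a zero of $W$ at which $\nabla W$ has an eigenvalue with negative real part.
\end{lem}

\begin{lem}\label{l3}
Let $W$ be any compactly supported $C^1$ vector field on $\R^3$. Consider the points whose trajectories converge, as $s\to-\infty$, to a zero of $W$ at which $\nabla W$ has an eigenvalue with negative real part. These points form a set of measure zero.
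\end{lem}

\begin{lem}\label{l4}
Let $\ga>0$ and $\kappa\in\R$. Let $V\in C^1(\R^{3+1})$ be a divergence free field with period $S_0$ which satisfies (\ref{sub}), and assume $\sup_s\|\curl V(\cdot,s)\|_{L^q}<\infty$ for some $q\in(3,\infty)$. Let $Z\not\equiv0$ be a continuous vector field with period $S_0$ which satisfies (\ref{ode}) along every trajectory. Then there are $c,R_1>0$ and $\Lambda>1$ such that
$$
\big|\{y:\ R\le|y|\le\Lambda R,\ \ |Z(y,s)|\ge cR^{-\kappa/\ga}\}\big|\ge cR^3\qquad\forall R\ge R_1,\ \forall s\in\R .
$$
\end{lem}

\begin{lem}\label{l5}
There is an absolute constant $\vare_0>0$ with the following property. If $v$ is a classical solution of (E) on $\R^3\times(-\infty,-1]$, and $|v(x,t)|\le\vare_0|t|^{-1}\max\{|x|,R_*\}$ for some $R_*>0$, then $\curl v\equiv0$.
\end{lem}

\pf{Theorem \ref{t3}} Combine Lemma \ref{l2} with Lemma \ref{l3}, applied to $\chi W$, where $\chi\in C_c^\infty(D)$ equals $1$ near $K$. For the last assertion take $K=\overline G$, which is backward invariant, and use the continuity of $\Om$. $\square$

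\pf{Theorem \ref{t2}} We first show that (\ref{grad}) implies the $L^q$ condition. This is the far field maximum principle of \cite{cha}, written along trajectories. Enlarge $R_0$ so that $|\nabla V|\le\frac12$ for $|y|\ge R_0$. In that region (\ref{ode}) gives $\frac d{ds}|\Om|^2\le-|\Om|^2$ along trajectories, so $|y|^{2/(3\ga)}|\Om|^2$ is nonincreasing along them by (\ref{out}). Every backward trajectory from that region reaches $\partial B_{R_0}$. Hence $|\Om|\le C|y|^{-1/(3\ga)}$ there, and the $L^q$ condition holds for large $q$.

Since $V$ is nontrivial, $\Om\not\equiv0$. Lemma \ref{l4} with $Z=\Om$ and $\kappa=1$ gives (\ref{low}). It follows that $\int_{|y|\ge R}|\Om(y,s)|^rdy\ge c^{r+1}R^{3-r(\al+1)}$, which does not tend to zero as $R\to\infty$ if $r\le\frac3{\al+1}$. $\square$

\pf{Theorem \ref{t1}} (i) By (\ref{sub}) we have $|V|\le\frac{\vare_0}2|y|+C$. Since $\ga<0$, the solution (\ref{tr}) satisfies
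$$|v(x,t)|\le|t|^{-1}\Big(\frac{\vare_0}2|x|+C|t|^\ga\Big)\le\vare_0|t|^{-1}\max\{|x|,2C/\vare_0\}\qquad\mbox{for } t\le-1 .$$
Lemma \ref{l5} and the periodicity give $\Om\equiv0$.

(ii) The $L^q$ condition of Theorem \ref{t2} holds for $q>\max\{3,3\ga\}$, while (\ref{low}) fails. Hence $V$ is trivial.

(iii) Theorem \ref{t3} with $G=B_R$, for all $R\ge R_0$, gives $\Om\equiv0$. $\square$

\pf{Lemma \ref{l1}} The matrix $J=\nabla Y_s(a)$ satisfies $\partial_sJ=(\ga I+\nabla V)J$, so $\det J=e^{3\ga s}$. By $(SSE)_\al$ we have $\frac d{ds}V(Y_s,s)=-(1-\ga)V-\nabla P$. Therefore
$$
\frac\partial{\partial s}\big[J^TV(Y_s,s)\big]=(2\ga-1)J^TV(Y_s,s)+\nabla_a\Big[\big(\tfrac12|V|^2-P\big)(Y_s(a),s)\Big].
$$
Integration over $\mathcal C$ gives (\ref{kel}). Now let $\mathcal C$ bound a small flat disc $\Delta$ with normal $n$. Stokes' theorem on $\Delta$ and on the $C^1$ surface $Y_s(\Delta)$ turns (\ref{kel}) into
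$$\int_\Delta(\det J)\,J^{-1}\Om(Y_s,s)\cdot n=e^{(2\ga-1)s}\int_\Delta\Om(\cdot,0)\cdot n .$$
Shrinking $\Delta$ to a point, with $n$ arbitrary, we obtain (\ref{cau}). Differentiating (\ref{cau}) in $s$ gives (\ref{ode}). $\square$

\pf{Lemma \ref{l2}} Here $0<\ga<\frac12$. Put $z(\tau)=Y_{-\tau}(a)$, so that $z'=-W(z)$. Let $L$ be the set of limit points of $z(\tau)$ as $\tau\to\infty$. It is nonempty, compact and connected, and $\operatorname{dist}(z(\tau),L)\to0$.

\step{(A) The Bernoulli function:} We use the self-similar Bernoulli function, as in \cite{civ},
$$H=\frac12|W|^2+P-\frac{\ga(1-\ga)}2|y|^2 .$$
The stationary equation reads $(W\cdot\nabla)W=(2\ga-1)W+\ga(1-\ga)y-\nabla P$. Since $\curl W=\Om$, this is equivalent to
\begin{equation}\label{ber}
\nabla H=W\times\Om-(1-2\ga)W .
\end{equation}
Hence
\begin{equation}\label{mono}
\frac d{d\tau}H(z(\tau))=(1-2\ga)|W(z(\tau))|^2 .
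\end{equation}
As $H$ is bounded on $K$, $H(z(\tau))$ has a finite limit $h$, and $\int_0^\infty|W(z)|^2d\tau<\infty$. The function $W(z(\tau))$ is Lipschitz, so it tends to zero. Thus $W=0$ and $H=h$ on $L$.

\step{(B) A limit point with a large eigenvalue:} We claim that at some $y_*\in L$ the matrix $\nabla W(y_*)$ has an eigenvalue with real part at least $1+\ga$.

Suppose not, and put $N=\nabla W-(1+\ga)I=\nabla V-I$. The spectra of the matrices $N(y)$, $y\in L$, then lie in a compact subset of the open left half plane. By the Cauchy integral formula for the exponential, there is $\tau_1>0$ such that $|e^{\tau_1N(y)}|\le\frac14$ for all $y\in L$. Since $z'\to0$ and $\operatorname{dist}(z,L)\to0$, there are points $y_\tau\in L$ with
$$\sup_{\tau\le\sigma\le\tau+\tau_1}|N(z(\sigma))-N(y_\tau)|\to0\qquad\mbox{as }\tau\to\infty .$$
By (\ref{ode}), the function $\xi(\tau)=\Om(z(\tau))$ solves $\xi'=-N(z)\xi$, and so it never vanishes. Gronwall's inequality gives
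$$\xi(\tau)=\big(e^{\tau_1N(y_\tau)}+o(1)\big)\xi(\tau+\tau_1).$$
Hence $|\xi(\tau+\tau_1)|\ge2|\xi(\tau)|>0$ for all large $\tau$. This is impossible, because $\Om$ is bounded on $K$, and the claim follows.

The trace of $\nabla W$ is $3\ga$. The real parts of the other two eigenvalues of $\nabla W(y_*)$ therefore have sum at most $2\ga-1<0$. Thus $\nabla W(y_*)$ has an eigenvalue with negative real part. Having two nonzero eigenvalues, it also has rank at least two. It remains to prove that $L=\{y_*\}$.

\step{(C) Convergence:} Suppose that $L\ne\{y_*\}$. Two components $W_i,W_j$ have independent gradients at $y_*$. For a suitable vector $n$, the map
$$\Phi(y)=\big(W_i(y),\,W_j(y),\,n\cdot(y-y_*)\big)$$
is then a bi-Lipschitz $C^1$ diffeomorphism of an open neighborhood $U$ of $y_*$ onto a cube $(-\rho,\rho)^3$. Since $W=0$ on $L$, we have $\Phi(L\cap U)=\{(0,0)\}\times T$, where $T$ is relatively closed in $(-\rho,\rho)$ and contains $0$.

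The set $T$ has an interior point. Otherwise there would be numbers $t_-<0<t_+$ outside $T$ and arbitrarily close to $0$. The part of $L$ corresponding to $T\cap(t_-,t_+)=T\cap[t_-,t_+]$ would be open in $L$ and compact, hence equal to $L$. This would force $L=\{y_*\}$.

Let $\bar y\in L$ correspond to an interior point of $T$. If $r$ is small and $|y-\bar y|\le2r$, then the point $y^\sharp=\Phi^{-1}(0,0,\Phi_3(y))$ belongs to $L$, and $|y-y^\sharp|\le C|W(y)|$. We have $W(y^\sharp)=0$ and $H(y^\sharp)=h$. By (\ref{ber}), $|\nabla H|\le C|W|\le C|y-y^\sharp|$ on the segment from $y^\sharp$ to $y$. Therefore
\begin{equation}\label{loj}
|H(y)-h|\le C|y-y^\sharp|^2\le C|W(y)|^2\qquad\mbox{for }|y-\bar y|\le2r .
\end{equation}
The trajectory $z$ is not constant, so $W(z)$ never vanishes, and $g(\tau)=h-H(z(\tau))$ is positive and decreases to $0$. By (\ref{mono}) and (\ref{loj}) there is $c>0$ such that
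$$-\frac d{d\tau}\sqrt g=\frac{(1-2\ga)|W(z)|^2}{2\sqrt g}\ge c|z'|\qquad\mbox{whenever }|z-\bar y|\le2r .$$
Choose $\tau_0$ with $|z(\tau_0)-\bar y|<r$ and $\sqrt{g(\tau_0)}<cr$. As long as $z$ stays within distance $2r$ of $\bar y$, the length it travels after time $\tau_0$ is less than $r$. Hence it stays there forever and has finite length. So $z(\tau)$ converges, contrary to $L\ne\{y_*\}$. $\square$

\rem{2.1} The end of step (C) is the length argument of \L ojasiewicz. Convergence of gradient-like systems near an equilibrium with at most one neutral direction is a known principle; see \cite{hal-rau}. Here the boundedness of the vorticity and the value of $\dv W$ produce such an equilibrium, and this uses that the dimension is three. Lemma \ref{l3} is a standard consequence of the center-stable manifold theorem, and the covering argument for nonisolated zeros appears in \cite{pan-pil}. We give a direct proof.

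\pf{Lemma \ref{l3}} Let $F$ be the time $-1$ map of $W$, which is a $C^1$ diffeomorphism. Let $\mathcal S$ be the set of zeros described in the lemma. For $b\in\mathcal S$ the matrix $A=\nabla F(b)=e^{-\nabla W(b)}$ has an eigenvalue of modulus greater than $1$. Write $\R^3=E_u\oplus E_c$, where the invariant subspace $E_u\ne\{0\}$ corresponds to these eigenvalues and $E_c$ to the others. Choose $\vare>0$ and norms on these spaces such that
$$\|Ax\|\ge(1+4\vare)\|x\|\ \mbox{ on }E_u,\qquad\|Ax\|\le(1+\vare)\|x\|\ \mbox{ on }E_c,$$
and put $\|x\|=\max\{\|x_u\|,\|x_c\|\}$ on $\R^3$. Let $U_b$ be an open ball about $b$ on which $F-A$ has Lipschitz constant at most $\vare$, and let
$$T_b=\{x:\ F^n(x)\in U_b\mbox{ for all }n\ge0\}.$$

Take distinct $x,\tilde x\in T_b$, and put $d=x-\tilde x$ and $d'=F(x)-F(\tilde x)$. If $\|d_u\|\ge\|d_c\|$, then
$$\|d'_u\|\ge(1+3\vare)\|d_u\|,\qquad\|d'_c\|\le(1+2\vare)\|d_u\|\le\|d'_u\| .$$
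By induction $\|F^n(x)-F^n(\tilde x)\|\to\infty$, which is impossible in $U_b$. Hence $\|d_u\|<\|d_c\|$. Thus $T_b$ is a Lipschitz graph over a subset of $E_c$, and it has measure zero.

By Lindel\"of's theorem, countably many balls $U_{b_j}$ cover $\mathcal S$. If $F^n(a)$ converges to a point of $\mathcal S$, then $F^n(a)\in T_{b_j}$ for some $j$ and $n$. So $a$ belongs to the null set $\bigcup_{j,n}F^{-n}(T_{b_j})$. $\square$

\pf{Lemma \ref{l4}}

\step{(A) The velocity:} Fix $s$. By the Calder\'on--Zygmund theorem, the matrix field $\Gamma=\nabla\curl(-\Delta)^{-1}\curl V$, defined through Riesz transforms, satisfies $\|\Gamma\|_{L^q}\le C\|\curl V\|_{L^q}$. The difference $\nabla V-\Gamma$ is harmonic. Its value at a point therefore equals its average against a smooth radial bump function of radius $R$ centered there. As $R\to\infty$, the average of $\Gamma$ is $O(R^{-3/q})$. The average of $\nabla V$ is $o(1)$, by an integration by parts and (\ref{sub}). Hence $\nabla V=\Gamma$. Together with Morrey's inequality this gives
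\begin{equation}\label{mor}
\sup_s\|\nabla V(\cdot,s)\|_{L^q}<\infty,\qquad|V(y,s)|\le C|y|^{1-3/q}\quad\mbox{for }|y|\ge1 .
\end{equation}

\step{(B) Escaping particles:} By (\ref{ode}), on each trajectory $Z$ vanishes either identically or nowhere. So the open set $\{Z(\cdot,0)\ne0\}$ is not empty. The set of $a$ with $|Y_s(a)|\le R_0$ for all $s\ge0$ has measure zero, since $Y_s$ multiplies volumes by $e^{3\ga s}$. Thus there are a closed ball $G$ and a time $s_1\ge0$ such that $|Y_{s_1}(a)|>R_0$ and $|Z(Y_{s_1}(a),s_1)|\ge c_0>0$ for all $a\in G$.

For $a\in G$ and $s\ge s_1$, (\ref{out}) gives $|Y_s(a)|\ge R_0e^{\ga(s-s_1)/2}$. By (\ref{mor}),
$$\Big|\frac d{ds}\log\big(e^{-\ga s}|Y_s(a)|\big)\Big|\le C|Y_s(a)|^{-3/q},$$
and the right side is integrable on $[s_1,\infty)$, uniformly in $a\in G$. Hence, with constants $c_2>c_1>0$,
\begin{equation}\label{rad}
c_1e^{\ga s}\le|Y_s(a)|\le c_2e^{\ga s}\qquad\forall a\in G,\ \forall s\ge s_1 .
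\end{equation}

\step{(C) The total stretching:} By H\"older's inequality and a change of variables,
$$\int_{s_1}^\infty\!\!\int_G|\nabla V(Y_s(a),s)|\,da\,ds\le|G|^{1-1/q}\int_{s_1}^\infty e^{-3\ga s/q}\|\nabla V(\cdot,s)\|_{L^q}\,ds<\infty .$$
So $\int_{s_1}^\infty|\nabla V(Y_s(a),s)|\,ds$ is bounded on some set $G'\subset G$ of positive measure. By (\ref{ode}),
\begin{equation}\label{zlow}
|Z(Y_s(a),s)|\ge c_3e^{-\kappa s}\qquad\forall a\in G',\ \forall s\ge s_1,
\end{equation}
with $c_3>0$. Given $s\in\R$ and $R\ge R_1:=c_1e^{\ga s_1}$, choose $\sigma\in s+S_0\mathbb Z$ with $R\le c_1e^{\ga\sigma}<e^{\ga S_0}R$. Then $\sigma\ge s_1$. By (\ref{rad}), the set $Y_\sigma(G')$ lies in $\{R\le|y|\le\Lambda R\}$ with $\Lambda=c_2e^{\ga S_0}/c_1$. Its measure is $e^{3\ga\sigma}|G'|\ge cR^3$. On this set $|Z(\cdot,s)|=|Z(\cdot,\sigma)|\ge cR^{-\kappa/\ga}$ by (\ref{zlow}). $\square$

\pf{Lemma \ref{l5}} We use the local pressure projection of Wolf \cite{wolf}. For $f\in L^2(B_1)$, the Stokes problem
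$$-\Delta\psi+\nabla\pi=f,\qquad\dv\psi=0,\qquad\psi\in H^1_0(B_1),\qquad\int_{B_1}\pi=0$$
has a unique solution, and $\|\pi\|_{L^2}\le C\|f\|_{H^{-1}}$, $\|\nabla\pi\|_{L^2}\le C\|f\|_{L^2}$; see \cite[Chapter IV]{gal}. Put $Qf=\nabla\pi$. Then $Q\nabla\phi=\nabla\phi$ for $\phi\in H^1(B_1)$, and $\pi$ is harmonic if $\dv f=0$. In this proof all constants $C$ are absolute.

Let $\mathcal A$ be the space of gradients of harmonic polynomials of degree at most two. Define
$$e(R,t)=R^{-5/2}\min_{\ell\in\mathcal A}\|v(\cdot,t)-\ell\|_{L^2(B_R)},\qquad\mathcal E=\sup_{R\ge R_*,\ t\le-1}|t|\,e(R,t).$$
By hypothesis $\mathcal E<\infty$. It suffices to show that $\mathcal E=0$.

Fix $R\ge R_*$. The field $u(x,t)=v(Rx,t)/R$ solves (E), and $|u|\le m:=\vare_0/|t|$ on $B_1$. Let $w=(I-Q)u$, which is a $C^1$ function of $t$ with values in $L^2(B_1)$. At a fixed time $t$, let $\ell$ be the orthogonal projection of $u$ onto $\mathcal A$ in $L^2(B_1)$. Then $\|u-\ell\|_{L^2(B_1)}=e:=e(R,t)$ and $\|\ell\|_{C^1(B_1)}\le Cm$. With $g=Q(u-\ell)$ we have $u=\ell+g+w$, and $g$ is the gradient of a harmonic function. Thus $w$ is $C^1$ and divergence free in $B_1$, and
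$$\|w\|_{L^2(B_1)}+\|g\|_{C^2(B_{3/4})}\le Ce .$$
Put
$$f=\dv(u\otimes u-\ell\otimes\ell)=(u\cdot\nabla)w+(u\cdot\nabla)g+((u-\ell)\cdot\nabla)\ell .$$
The first expression shows that $\|f\|_{H^{-1}(B_1)}\le Cme$. Since $(\ell\cdot\nabla)\ell$ is a gradient, applying $I-Q$ to (E) gives $\partial_tw+f=\nabla\pi$, where $\nabla\pi=Qf$ and $\|\pi\|_{L^2}\le Cme$. Fix $0\le\chi\in C_c^\infty(B_{3/4})$ with $\chi=1$ on $B_{1/2}$. Then
\begin{align*}
\frac12\frac d{dt}\int|w|^2\chi&=\int\Big(\frac12|w|^2u-\pi w\Big)\cdot\nabla\chi-\int\big[(u\cdot\nabla)g+((u-\ell)\cdot\nabla)\ell\big]\cdot w\,\chi\\
&\le Cme^2\le C\vare_0\mathcal E^2|t|^{-3}.
\end{align*}
As $\|w\|_{L^2}\le C\mathcal E/|t|\to0$ for $t\to-\infty$, integration in time yields
$$\|w(\cdot,t)\|_{L^2(B_{1/2})}\le C\sqrt{\vare_0}\,\mathcal E/|t| .$$
The first order Taylor polynomial of $g$ at the origin belongs to $\mathcal A$, and it differs from $g$ by at most $Ce|x|^2$ on $B_{1/2}$. Hence, for $0<\theta\le\frac12$,
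$$|t|\,e(\theta R,t)\le C\big(\theta+\theta^{-5/2}\sqrt{\vare_0}\big)\mathcal E .$$
Choose first $\theta$ and then $\vare_0$ so that the right side is at most $\mathcal E/2$. Every radius in $[R_*,\infty)$ has the form $\theta R$ with $R\ge R_*$. Therefore $\mathcal E\le\mathcal E/2$, and $\mathcal E=0$. $\square$

\pf{Theorem \ref{t4}}

\step{(A) The period:} Suppose that there are nontrivial solutions $V_n$ which satisfy the bounds in (i) and have periods $S_n\to0$. The radius $R_0$ can be chosen independently of $n$. If $|\nabla V_n|\le\frac12$ on $\overline B_{R_0}\times\R$, then along every trajectory $\frac d{ds}|\Om_n|^2\le-|\Om_n|^2$ for all sufficiently negative $s$. Since $\Om_n$ is bounded, this forces $\Om_n\equiv0$. After a translation in time we may therefore assume that $\max_{\overline B_{R_0}}|\nabla V_n(\cdot,0)|\ge\frac12$. Along a subsequence, $V_n(\cdot,0)\to U$ in $C^1_{loc}$, and $\nabla U\not\equiv0$.

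Let $\sigma_n\in[0,S_n]$, and let $\tilde U$ be any subsequential $C^1_{loc}$ limit of $V_n(\cdot,\sigma_n)$. Testing the equation with $\curl\varphi$, $\varphi\in C_c^\infty$, we get
$$\Big|\int\big(V_n(y,\sigma_n)-V_n(y,0)\big)\cdot\curl\varphi\,dy\Big|\le C_\varphi S_n\to0 .$$
So $\tilde U-U$ is curl free, divergence free and sublinear, hence constant. By compactness it follows that $\nabla V_n(y,s)\to\nabla U(y)$, uniformly in $s$ and locally uniformly in $y$.

Denote the average over a period by a bar. Along a further subsequence, $\overline V_n\to\overline V$ in $C^1_{loc}$, where $\nabla\overline V=\nabla U$. Averaging the equation gives
$$(1-\ga)\overline V_n+\ga(y\cdot\nabla)\overline V_n+\overline{(\nabla V_n)V_n}=-\nabla\overline P_n .$$
The third term equals $(\nabla U)\overline V_n+o(1)$, so it converges to $(\overline V\cdot\nabla)\overline V$ locally uniformly. Hence $\overline P_n-\overline P_n(0)$ converges in $C^1_{loc}$, and $\overline V$ is a nontrivial stationary solution satisfying (\ref{sub}). This contradicts Theorem \ref{t1}(iii).

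\step{(B) The entropy:} We use Yomdin's theorem \cite{yom}: if $F$ is a $C^\infty$ self-map of a compact manifold and $\mathcal C$ is a compact $C^\infty$ curve, then
$$\limsup_{n\to\infty}\frac1n\log\operatorname{length}F^n(\mathcal C)\le h_{top}(F).$$
Since $\Om(\cdot,0)\not\equiv0$, there is a circle $\mathcal C$ on which $V(\cdot,0)$ has nonzero circulation. Take $R\ge R_0$ with $\mathcal C\subset B_R$. The curves $\mathcal C_n=Y_{-nS_0}(\mathcal C)$ lie in $B_R$, where $V$ is bounded. By (\ref{kel}) and the periodicity,
\begin{equation}\label{len}
\operatorname{length}\mathcal C_n\ge c\,e^{(1-2\ga)nS_0},\qquad c>0 .
\end{equation}

Let $\chi\in C_c^\infty(\R^3)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_R$. Let $F$ be the flow map of $\ga y+\chi V$ from time $0$ to time $-S_0$. Then $F^n(\mathcal C)=\mathcal C_n$. For large $|y|$ we have $F(y)=e^{-\ga S_0}y$, so $F$ extends to a $C^\infty$ diffeomorphism of the sphere $\R^3\cup\{\infty\}$.

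Both flows satisfy (\ref{out}). Hence they have the same bounded trajectories, namely those which stay in $\overline B_{R_0}$ for all time, and $F^{-n}(a)\to\infty$ for every $a\notin K_0$. By the Poincar\'e recurrence theorem, every $F$-invariant probability measure is carried by $K_0\cup\{\infty\}$. The variational principle now gives $h_{top}(F)=h_{top}(F|_{K_0})=h_{top}(Y_{S_0}|_{K_0})$. Since $1-2\ga=\frac{\al-1}{\al+1}$, the assertion follows from (\ref{len}) and Yomdin's theorem. $\square$

\pf{Theorem \ref{t5}} The identity (\ref{ber}) holds for every $\ga$. For $\ga=\frac12$ it reads $\nabla H=W\times\Om$. In particular $H\in C^3$.

\step{(A) The function $H$ is not constant:} Suppose that it is. On the nonempty open set $\{\Om\ne0\}$ we then have $W=f\Om$ with $f\in C^2$, and taking the divergence gives $\Om\cdot\nabla f=\frac32$. Moreover $f$ has no zeros there. Indeed, at a zero we would have $\Om=\curl(f\Om)=\nabla f\times\Om$, and so $\Om=0$.

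Take $a$ with $\Om(a)\ne0$. The backward trajectory $z(\tau)=Y_{-\tau}(a)$ is bounded, and it stays in $\{\Om\ne0\}$ by (\ref{cau}). Along it $\frac d{d\tau}f=-\frac32f$. In terms of the parameter $\rho=\frac23f(z(\tau))$, which tends to $0$, it solves $dz/d\rho=\Om(z)$. So $z$ has a limit $b$ as $\rho\to0$. A nonconstant integral curve of the $C^1$ field $\Om$ cannot reach a zero of $\Om$ at a finite value of the parameter. Hence $\Om(b)\ne0$ and $f(b)=0$, a contradiction.

\step{(B) A periodic orbit on each regular level:} By (A) and Sard's theorem, $H$ has uncountably many nonempty regular level sets $\Sigma$. On such a surface, $W$ and $\Om$ are tangent and linearly independent. For large $R$ the set $\Sigma\cap\overline B_R$ is nonempty, compact and backward invariant. By Birkhoff's recurrence theorem it contains a point $b$ with $Y_{-\tau_n}(b)\to b$ for some $\tau_n\to\infty$.

Let $\phi(\rho)$, $|\rho|<\vare$, be the integral curve of $\Om$ with $\phi(0)=b$. The points $Y_s(\phi(\rho))$ with $|s|<1$ and $|\rho|<\vare/2$ cover a neighborhood of $b$ in $\Sigma$. Hence there are $\tau>1$ and $|\rho_0|<\vare/2$ such that $Y_{-\tau}(b)=\phi(\rho_0)$. Put $\theta=e^{-3\tau/2}<\frac12$. By (\ref{cau}), $\rho\mapsto Y_{-\tau}(\phi(\rho))$ is an integral curve of $\theta\Om$. Therefore
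$$Y_{-\tau}(\phi(\rho))=\phi(\rho_0+\theta\rho)\qquad\mbox{for }|\rho|<\vare .$$
The choice $\rho=\rho_0/(1-\theta)$ gives a periodic orbit in $\Sigma$. It is not constant, since $W\ne0$ on $\Sigma$. Different levels give different orbits.

\step{(C) The axisymmetric case:} The axis is invariant and contains no nonconstant periodic orbit. So each orbit found in (B) projects either to a zero or to a simple closed orbit of $(W^r,W^z)$ in $\{r>0\}$. In the second case, rotating the enclosed region about the axis gives a bounded invariant solid torus, which contradicts $\det\nabla Y_s=e^{3s/2}$. Thus all these orbits are circles about the axis, and they project to distinct zeros. $\square$

\section{Remarks on the MHD system}

Lemma \ref{l4} does not use the momentum equation, so it also applies to the magnetic field $b$ in the ideal magnetohydrodynamic equations
$$
\mathrm{(MHD)}\left\{\begin{aligned}
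&\frac{\partial v}{\partial t}+(v\cdot\nabla)v=(b\cdot\nabla)b-\nabla\Big(p+\frac12|b|^2\Big),\\
&\frac{\partial b}{\partial t}+(v\cdot\nabla)b=(b\cdot\nabla)v,\qquad\dv v=\dv b=0 .
\end{aligned}\right.
$$
With (\ref{tr}) and $b(x,t)=|t|^{\ga-1}B(y,s)$, the system takes the form
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\frac{\partial V}{\partial s}+(1-\ga)V+(W\cdot\nabla)V=(B\cdot\nabla)B-\nabla\Big(P+\frac12|B|^2\Big),\\
&\frac{\partial B}{\partial s}+(1-\ga)B+(W\cdot\nabla)B=(B\cdot\nabla)V,\qquad\dv V=\dv B=0 .
\end{aligned}\right.
\end{equation}
The next theorem contains the cases $\al>-1$ of \cite[Theorem 3.1]{cha}. It has the critical rates for both fields and no hypothesis on $\nabla V$, and for $\al<0$ it allows $B$ to grow.

\begin{thm}
Let $\al>-1$, and let $(V,B)\in C^1(\R^{3+1})$ be a time periodic solution of (\ref{mhd}) such that, as $|y|\to\infty$,
$$|V(y,s)|=o(|y|),\qquad|\Om(y,s)|=o(|y|^{-\al-1}),\qquad|B(y,s)|=o(|y|^{-\al}).$$
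Then $B\equiv0$ and $V$ is independent of $y$.
\end{thm}

\noindent{\bf Proof } The field $V$ satisfies the hypotheses of Lemma \ref{l4} for large $q$. The second equation of (\ref{mhd}) is (\ref{ode}) with $Z=B$ and $\kappa=1-\ga$, so that $\kappa/\ga=\al$. If $B\not\equiv0$, the lemma contradicts $|B|=o(|y|^{-\al})$. Hence $B\equiv0$. Then $V$ solves $(SSE)_\al$, and Theorem \ref{t1}(ii) applies. $\square$

\end{document}
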